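\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\KS}{KS}

\title{Analytic models and the conjugacy problem for diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that topological conjugacy of real-analytic diffeomorphisms is neither
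Borel nor classifiable by countable structures on any closed manifold of
dimension at least three, and on any closed surface of non-negative Euler
characteristic. The same holds for smooth Kupka--Smale diffeomorphisms of any
closed manifold of dimension at least two. This answers two questions of
Gorodetski, the first one apart from surfaces of negative Euler characteristic.
We encode linear orders by homeomorphisms arising from a tower of conjugated
rotations, and then correct the tower level by level to obtain analytic models.
\end{abstract}

\maketitle

In his 1962 address \cite{Sma63}, Smale proposed to classify the diffeomorphisms
of a closed manifold up to topological conjugacy. Descriptive set theory gives
two ways of showing that such a program must fail. One can prove that the set of
conjugate pairs is not Borel, as Foreman, Rudolph and Weiss did for ergodic
transformations in \cite{FRW11}. Or one can prove that countable structures
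cannot serve as complete invariants, as Hjorth did for homeomorphisms of the
square in \cite{Hjo00}. For $\mathrm{C}^\infty$-diffeomorphisms, Foreman and
Gorodetski \cite{FG22} ruled out complete numerical invariants in dimension at
least two and showed that conjugacy is not Borel in dimension at least five.
Peng \cite{Pen25} ruled out classification by countable structures in dimension
at least two.

Smooth constructions of this kind insert infinitely many independent pieces of
dynamics into disjoint regions, which the identity theorem forbids for
real-analytic maps. Gorodetski therefore asked whether the real-analytic
diffeomorphisms of a given closed manifold of dimension at least two can be
classified by complete invariants, and whether their conjugacy relation is
Borel. He asked the same for Kupka--Smale diffeomorphisms (see
\cite[Questions 1.1 and 1.2]{BCF23}). For \emph{measure-theoretic} isomorphism,
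Banerjee and Kunde \cite{BK17} have an anti-classification theorem for
real-analytic maps of the two-torus. For topological conjugacy we know of no
manifold on which either Borel question had been decided. We prove the following.

\begin{theorem*}
Let $M$ be a closed connected real-analytic manifold with $\dim M\geq 2$.
Topological conjugacy is not Borel, and is not classifiable by countable
structures, on each of the following classes.
\begin{enumerate}[(i)]
\item The real-analytic diffeomorphisms of $M$, provided that $M$ is not a
surface of negative Euler characteristic.
\item The smooth Kupka--Smale diffeomorphisms of $M$.
\end{enumerate}
\end{theorem*}

Our method does not reach the surfaces excluded in (i), see Remark~\ref{rem:open}.

The strategy comes from the construction of topological models for distal
systems by Edeko and Kreidler \cite{EK23}, which builds on work of Lindenstrauss
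\cite{Lin99} and Derrien \cite{Der00}. They climb a tower of extensions and, at
each level, trade a measurable cocycle for a cohomologous continuous one, using a
transfer map close to the identity. The outcome is a regular system in the
isomorphism class of a rough one. We do the same with ``continuous'' and
``analytic'' in place of ``measurable'' and ``continuous''. All coding, and the
construction of all conjugacies, can then be done with homeomorphisms, where
cutting and pasting is allowed.

Several other ingredients are borrowed. Our towers are those of the
approximation by conjugation method of Anosov and Katok \cite{AK70}.
Approximation by products of shears goes back to Anders\'en \cite{And90}. The use
of entire conjugacies which are almost trivial on a complex domain, followed by
surgery, is due to Berger \cite{Ber24}. The coding of linear orders by intervals
follows Hjorth's treatment of interval homeomorphisms in \cite{Hjo00}.

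\textbf{Organization of the article.} Section~1 provides analytic models for
limits of towers, see Theorem~\ref{thm:tower}. In Section~2 we build one
particular tower and study conjugacy between its limits, see
Lemma~\ref{lem:conj} and Proposition~\ref{prop:wall}. Section~3 moves these
systems from the torus to other manifolds, see Theorem~\ref{thm:models}. The
theorem above is proved in Section~4 as part of Theorem~\ref{thm:main}.

\textbf{Preliminaries and notation.} Closed manifolds are connected, ``smooth''
means $\mathrm{C}^\infty$, and ``analytic'' means real-analytic. The analytic
sets of descriptive set theory are called $\Sigma^1_1$. For a compact metric
space $M$ we equip $\Homeo(M)$ with the complete metric $d(P,P')$ given by the
sum of the uniform distances between $P,P'$ and between $P^{-1},P'^{-1}$.
Conjugacy always means conjugacy in $\Homeo(M)$ and is written $P\sim P'$. A
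homeomorphism is \emph{supported} in a set if it is the identity outside that
set. Orbits are two-sided, and $z$ is \emph{recurrent} if it lies in the closure
of $\{P^kz\mid k\neq0\}$.

A smooth diffeomorphism is \emph{Kupka--Smale} if its periodic points are
hyperbolic and their stable and unstable manifolds meet transversally. These
maps and the analytic diffeomorphisms form Borel subsets $\KS(M)$ and
$\Diff^{\mathrm{an}}(M)$ of the Polish group $\Diff^\infty(M)$. An equivalence
relation is \emph{classifiable by countable structures} if it is Borel reducible
to isomorphism of countable structures in a countable language. Besides Suslin's
theorem and Jankov--von Neumann uniformization (see \cite[14.11 and 18.1]{Kec95})
we use three known results.

\begin{enumerate}[(F1)]
\item Every closed analytic manifold embeds analytically into a Euclidean space,
and every smooth map between closed analytic manifolds is a
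$\mathrm{C}^1$-limit of analytic maps (see \cite{Mor58}, \cite{Gra58} and
\cite[Section 2.5]{Hir76}). In particular, diffeomorphic closed analytic
manifolds are analytically diffeomorphic.
\item Isomorphism of linear orders on $\N$ is a complete $\Sigma^1_1$ set, and
hence not Borel (see \cite{FS89}).
\item If a Baire measurable map from $\R^\N$ to countable structures sends $t$
and $t'$ to isomorphic structures whenever $t_i-t_i'\to0$, then it sends a
comeager set into one isomorphism class. This is Hjorth's theorem for the
turbulent action of $c_0$ on $\R^\N$ (see \cite[Chapter 3]{Hjo00}).
\end{enumerate}

An \emph{analytic model} for $P\in\Homeo(M)$ is an element of
$\Diff^{\mathrm{an}}(M)$ conjugate to $P$. By (F1), such a model exists as soon
as $P$ preserves some analytic structure on the topological manifold $M$ whose
underlying smooth manifold is diffeomorphic to $M$.

Finally, we set $\T=\R/\Z$, $R_t(x,y)=(x+t,y)$ and
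$K_0=\T\times[\frac1{20},\frac{19}{20}]\subset\T^2$.

\section{Analytic models for towers of rotations}

We first describe the systems which are to be made analytic.

\begin{definition}
For $q\in\N$ let $\mathcal{H}_q$ be the set of time-one maps of the Hamiltonian
vector fields $\xi_k=(\partial_yk,-\partial_xk)$, where $k\colon\T^2\to\R$ is
smooth, $\frac1q$-periodic in $x$, and has support in
$\T\times(\frac14,\frac34)$.

A \emph{tower} is a sequence $(\alpha_n,\mathcal{K}_n)_{n\geq1}$, where
$\alpha_n$ is a rational number with reduced denominator $q_n$ and
$\mathcal{K}_n\subset\mathcal{H}_{q_n}$ is compact in $\Homeo(\T^2)$. A
\emph{branch} is a sequence $(h_n)\in\prod_n\mathcal{K}_n$. For a branch we put
$H_0=\id$ and
\[
H_n=h_1\circ\dots\circ h_n,\qquad f_n=H_nR_{\alpha_{n+1}}H_n^{-1}.
\]
\end{definition}

Since $h_n$ commutes with $R_{\alpha_n}$, we also have
$f_{n-1}=H_nR_{\alpha_n}H_n^{-1}$. Thus $f_n$ is close to $f_{n-1}$ when
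$\alpha_{n+1}$ is close to $\alpha_n$. The limits obtained in this way are
rotations on an open set, so they are analytic only in trivial cases. They
nevertheless have analytic models.

\begin{theorem}\label{thm:tower}
One can assign a number $\delta_n>0$ to every initial segment
$(\alpha_m,\mathcal{K}_m)_{m\leq n}$ in such a way that the following holds for
each tower with $|\alpha_{n+1}-\alpha_n|<\delta_n$ for all $n$. The limit
$\alpha=\lim_n\alpha_n$ exists, and for every branch the limit $f=\lim_nf_n$
exists in $\Homeo(\T^2)$ and has these properties.
\begin{enumerate}[(i)]
\item It has an area-preserving analytic model $\tilde f$ which is a Borel
function of the branch.
\item It is conjugate, by a homeomorphism supported in $K_0$, to a smooth
diffeomorphism $F$ which preserves an analytic structure on $\T^2$. This
structure is compatible with the standard smooth structure and is the standard
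analytic structure outside $K_0$.
\item There is a smooth path of diffeomorphisms from $R_\alpha$ to $F$, all of
which agree with $R_\alpha$ outside $K_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $\Z$ act on the group $\Homeo(\T^2)$ through conjugation by $R_\alpha$. Then
$fR_\alpha^{-1}$ generates a cocycle, and two such cocycles are cohomologous
exactly when the corresponding maps are conjugate. Part (i) thus says that a
continuous cocycle is cohomologous to an analytic one. It takes the place that
Derrien's theorem has in \cite{EK23}.
\end{remark}

For the proof we complexify. Write $\T^2_\C=(\C/\Z)^2$ and
\[
V=\{(x,y)\in\T^2_\C \mid |\operatorname{Im}x|\leq1,\ |y|\leq\tfrac18\}.
\]
Let $\mathcal{E}_q$ be the group of biholomorphisms of $\T^2_\C$ which commute
with $R_{1/q}$ and restrict to area-preserving diffeomorphisms of $\T^2$. The
next lemma deals with a single level of a tower.

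\begin{lemma}\label{lem:approx}
For $h\in\mathcal{H}_q$ and $\varepsilon>0$ there is $\tilde h\in\mathcal{E}_q$
which is $\varepsilon$-close to $h$ on $\T^2$ and $\varepsilon$-close to the
identity on $V$.
\end{lemma}

\begin{proof}
Let $k$ be a Hamiltonian for $h$ as in the definition. It is the
$\mathrm{C}^1$-limit of its partial Fourier sums $\sum_mc_m(y)e^{2\pi imx}$ in
$x$. Here $m\in q\Z$, and $c_m$ is smooth, $1$-periodic and zero on
$[-\frac14,\frac14]$. The functions
\[
c_{m,\tau}(y)=\frac1{\sqrt{4\pi\tau}}\int_\R c_m(v)\,e^{-(y-v)^2/4\tau}\,
\mathrm{d}v
\]
are entire and $1$-periodic, and converge to $c_m$ in $\mathrm{C}^1(\T)$ as
$\tau\to0$. For complex $|y|\leq\frac16$ and real $|v|\geq\frac14$ we have
$\operatorname{Re}\,(y-v)^2\geq(|v|-\sqrt2/6)^2$. As $\sqrt2/6<\frac14$, it
follows that $c_{m,\tau}\to0$ uniformly on the disc $|y|\leq\frac16$.

Truncating the Fourier series of the $c_{m,\tau}$ symmetrically, we obtain real
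trigonometric polynomials $p$ with frequencies in $q\Z\times\Z$ which are
arbitrarily close to $k$ in $\mathrm{C}^1(\T^2)$ and arbitrarily small on
$\{|\operatorname{Im}x|\leq2,\ |y|\leq\frac16\}$. By Cauchy's estimates and
Gronwall's inequality we can choose $p$ so that the flow of the holomorphic
vector field $\xi_p$ exists up to time one on $\T^2\cup V$, and its time-one map
is $\frac\varepsilon2$-close to $h$ on $\T^2$ and to the identity on $V$.

Write $p=p_1+\dots+p_r$, where each $p_i$ has the form
$a\cos(2\pi(mx+ly)+c)$ with $a,c\in\R$, $m\in q\Z$ and $l\in\Z$. The field
$\xi_{p_i}$ is tangent to the level sets of $mx+ly$ and constant on them. Its
flow is therefore $S_i^t(z)=z+t\,\xi_{p_i}(z)$, which lies in $\mathcal{E}_q$ for
all real $t$. By the Lie--Trotter formula (see \cite[Section 4.8]{For17}), the
maps $(S_1^{1/n}\circ\dots\circ S_r^{1/n})^n$ converge to the time-one map of
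$\xi_p$ uniformly on every compact set on which that flow exists up to time one.
We take $\tilde h$ to be one of them with $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Fix a small absolute constant $\eta>0$. We recursively choose Borel maps
$\mathcal{K}_n\to\mathcal{E}_{q_n}$, $h\mapsto\tilde h$, with finite range. For a
branch we then write $\tilde H_0=\id$ and
\[
\tilde H_n=\tilde h_1\circ\dots\circ\tilde h_n,\qquad
\tilde f_n=\tilde H_nR_{\alpha_{n+1}}\tilde H_n^{-1},\qquad
C_n=\tilde H_nH_n^{-1}\in\Homeo(\T^2).
\]
Suppose that the first $n-1$ maps have been chosen. Given $\varepsilon>0$, apply
Lemma~\ref{lem:approx} to the elements of a sufficiently fine finite net in
$\mathcal{K}_n$. This gives a Borel map $h\mapsto\tilde h$ with finite range such
that $\tilde hh^{-1}$ moves the points of $\T^2$, and $\tilde h$ moves the points
of $V$, by less than $\varepsilon$. Now
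\[
C_n=\tilde H_{n-1}(\tilde h_nh_n^{-1})H_{n-1}^{-1}.
\]
The possible $H_{n-1}$ form a compact, hence equicontinuous, family, and there
are only finitely many possible $\tilde H_{n-1}$. So we can take $\varepsilon$
small enough that, for every branch,
\begin{equation}\label{eq:transfer}
d(C_n,C_{n-1})<2^{-n},\qquad
\tilde H_n\text{ is }\eta2^{-n}\text{-close to }\tilde H_{n-1}\text{ on }V.
\end{equation}
Since $\tilde H_nR_{\alpha_n}\tilde H_n^{-1}=\tilde f_{n-1}$, there is
$\delta_n\in(0,\eta2^{-n})$ such that $|\alpha_{n+1}-\alpha_n|<\delta_n$ implies,
for every branch,
\begin{equation}\label{eq:entire}
\tilde f_n^{\pm1}\text{ is }\eta2^{-n}\text{-close to }\tilde f_{n-1}^{\pm1}
\text{ on }\{|\operatorname{Im}x|,|\operatorname{Im}y|\leq n\}.
\end{equation}
This completes the recursion.

Consider a tower obeying these bounds. By \eqref{eq:entire}, the $\tilde f_n$ and
their inverses converge locally uniformly on $\T^2_\C$. The limit $\tilde f$
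restricts to an area-preserving analytic diffeomorphism of $\T^2$. It is a Borel
function of the branch, being a limit of such functions. By \eqref{eq:transfer},
the $C_n$ converge to a homeomorphism $C$. Hence $f_n=C_n^{-1}\tilde f_nC_n$
converges to $f=C^{-1}\tilde fC$. This proves (i).

On $V\cap\T^2$ we have $H_n=\id$, and so $C=\lim_n\tilde H_n$ there. By
\eqref{eq:transfer} and Cauchy's estimates, $C$ is analytic on
$\T\times[-\frac1{10},\frac1{10}]$ and within $O(\eta)$ of the identity in
$\mathrm{C}^1$ on this set. Likewise, \eqref{eq:entire} shows that $\tilde f$ is
within $O(\eta)$ of $R_\alpha$ in $\mathrm{C}^1(\T^2)$. Fix a smooth function
$\chi(y)$ with support in $(-\frac1{10},\frac1{10})$ which equals $1$ on
$[-\frac1{20},\frac1{20}]$. For small $\eta$ the map $\Theta=\id+\chi\cdot(C-\id)$
is a smooth diffeomorphism of $\T^2$. Put $F=\Theta^{-1}\tilde f\Theta$. Then
$\Theta^{-1}C$ is supported in $K_0$ and conjugates $f$ to $F$. Moreover, $F$
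preserves the pullback of the standard analytic structure under $\Theta$, and
$\Theta$ is analytic outside $K_0$. This proves (ii).

Finally, $F=R_\alpha+v$, where $v$ vanishes outside $K_0$ and has
$\mathrm{C}^1$-norm $O(\eta)$. For small $\eta$ the path $R_\alpha+tv$,
$0\leq t\leq1$, proves (iii).
\end{proof}

\section{Linear orders in topological dynamics}

We now construct a tower whose limits consist of countably many copies of one
transitive annulus map, surrounded by invariant circles.

Choose non-degenerate closed intervals $I_1,\dots,I_5$ and a Cantor set in
$(\frac14,\frac34)$, arranged as follows. The intervals $I_1,I_2$ are adjacent
and lie strictly to the left of the Cantor set. The intervals $I_3,I_4,I_5$ are
consecutively adjacent and lie strictly to its right. Here adjacent intervals
share exactly one endpoint. Let $I_6,I_7,\dots$ be the closures of the bounded
gaps of the Cantor set. We order $Q=\{6,7,\dots\}$ by the position of these
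intervals, so that $Q$ has the order type of the rationals.

Our parameter space is the compact space $\Omega$ of all pairs
$\omega=(A,\theta)$ with $A\subset Q$ and $\theta\in[0,\frac14]^\N$. We write
$A^+=A\cup\{1,\dots,5\}$, $Z=\T\times[0,1]$ and $Z_j=\T\times I_j$. Fix a smooth
function $b\colon[0,1]\to[0,1]$ with $b(0)=b(1)=0$ and $b(\frac12)=1$, and define
\[
\sigma_j^\theta\colon Z\to Z_j,\qquad
(x,y)\mapsto(x+\theta_jb(y),\,\ell_j(y)),
\]
where $\ell_j\colon[0,1]\to I_j$ is the increasing affine bijection. These maps
commute with all $R_t$ and multiply area by a constant.

For $q\geq5$ take a radial Hamiltonian with compact support in the open unit
square whose time-one map turns the concentric disc of radius
$\frac12-\frac1q$ by a right angle. Placing an affine copy of this map in each
cell $[\frac iq,\frac{i+1}q]\times[0,1]$ gives a diffeomorphism $k^{(q)}$ of $Z$.
It is the time-one map of a $\frac1q$-periodic Hamiltonian with compact support
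in the interior of $Z$. It changes the $x$-coordinate by at most $\frac1q$, and
it maps the circle $\Gamma=\T\times\{\frac12\}$ to a curve passing within
$\frac2q$ of every point of $Z$.

Start with $\alpha_1=\frac15$, $G_0=\id$ and $g_0=R_{\alpha_1}$. Given
$\alpha_n$, put $k_n=k^{(q_n)}$ and $G_n=k_1\circ\dots\circ k_n$, and let
\[
h_n^\omega=
\begin{cases}
\sigma_j^\theta k_n(\sigma_j^\theta)^{-1}&\text{on }Z_j
\text{ for }j\in A^+,\ j\leq n,\\
\id&\text{elsewhere on }\T^2.
\end{cases}
\]
Then $h_n^\omega\in\mathcal{H}_{q_n}$ depends continuously on $\omega$, so
$\mathcal{K}_n=\{h_n^\omega\mid\omega\in\Omega\}$ is compact. Choose
$\alpha_{n+1}$ so that, with $g_n=G_nR_{\alpha_{n+1}}G_n^{-1}$,
\begin{enumerate}[(a)]
\item $|\alpha_{n+1}-\alpha_n|<\min(\delta_n,2^{-n}q_n^{-2})$ and
$q_{n+1}\geq2q_n$,
\item $G_n$ maps points at distance at most $2/q_{n+1}$ to points at distance
less than $1/(2n+2)$,
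\item $d(g_n,g_{n-1})<2^{-n}\min(1,r_1,\dots,r_{n-1})$.
\end{enumerate}
All three conditions hold for every rational $\alpha_{n+1}\neq\alpha_n$
sufficiently close to $\alpha_n$. It remains to define $r_n$. By (b) at the
previous step, or directly if $n=1$, the curve $G_n(\Gamma)$ passes within
$1/(2n)$ of every point of $Z$. By (b) at the present step, the $g_n$-orbit of a
point of this curve therefore meets every open ball of radius $1/n$. Having such
an orbit is an open condition in $\Homeo(Z)$. We choose $r_n>0$ so that it holds
on the closed $r_n$-ball about $g_n$.

From now on $\alpha=\lim_n\alpha_n$. This number is irrational, because
$|\alpha-\alpha_n|\leq q_n^{-2}$ for all $n$. Let $g=\lim_ng_n$, and let
$f_\omega$ be the limit belonging to the branch $(h_n^\omega)$. Then
Theorem~\ref{thm:tower} applies to $f_\omega$, the map $\omega\mapsto f_\omega$
is Borel, and
\begin{equation}\label{eq:model}
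f_\omega=
\begin{cases}
\sigma_j^\theta\,G_{j-1}^{-1}\,g\,G_{j-1}\,(\sigma_j^\theta)^{-1}
&\text{on }Z_j\text{ for }j\in A^+,\\
R_\alpha&\text{elsewhere.}
\end{cases}
\end{equation}

\begin{lemma}\label{lem:annuli}
Let $\omega=(A,\theta)\in\Omega$ and $j\in A^+$.
\begin{enumerate}[(i)]
\item The points whose $f_\omega$-orbit is dense in $Z_j$ are dense in $Z_j$.
\item There is a continuous map $\pi_j\colon Z_j\to\T$ with
$\pi_j\circ f_\omega=\pi_j+\alpha$. It is unique up to an additive constant, and
the diameter of each of its fibers differs from $\theta_j$ by at most
$4/q_j+|I_j|$.
\end{enumerate}
In particular, $f_\omega$ has no periodic points.
\end{lemma}

\begin{proof}
By (c) we have $d(g,g_n)\leq r_n$ for all $n$. Hence any two non-empty open
subsets of $Z$ are met by a common $g$-orbit. Baire's theorem and
\eqref{eq:model} give (i).

The $x$-coordinate of $k_n^{-1}\circ\dots\circ k_j^{-1}$ semiconjugates
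$G_{j-1}^{-1}g_nG_{j-1}$ to the rotation by $\alpha_{n+1}$. Since
$\sum_{n\geq j}1/q_n\leq2/q_j$, these functions converge uniformly to a function
$\pi$ within $2/q_j$ of $x$. So $\pi_j=\pi\circ(\sigma_j^\theta)^{-1}$ satisfies
the equation in (ii), and $\pi_j(x,\ell_j(y))$ is within $2/q_j$ of
$x-\theta_jb(y)$. This gives the upper bound on the diameters. It also shows
that $\pi_j$ has degree one on each horizontal circle. Every fiber therefore
contains points with $y=0$ and with $y=\frac12$, which gives the lower bound.
Uniqueness follows from (i), as the difference of two solutions is invariant.
\end{proof}

Formula \eqref{eq:model} makes it easy to write down conjugacies.

\begin{lemma}\label{lem:conj}
In each of the following cases, $f_{(A,\theta)}$ and $f_{(A',\theta')}$ are
conjugate by a homeomorphism supported in $K_0$.
\begin{enumerate}[(i)]
\item $A=A'$ and $\theta_j-\theta_j'\to0$.
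\item $\theta=\theta'=0$ and $A'=\iota(A)$ for an order automorphism $\iota$ of
$Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose we are given homeomorphisms of some of the annuli $Z_j$ which fix their
boundaries pointwise and whose maximal displacements tend to zero as
$j\to\infty$. Extending by the identity gives a bijection of $\T^2$. It is a
uniform limit of continuous maps, and hence a homeomorphism. Applying this to
$\sigma_j^{\theta'}(\sigma_j^\theta)^{-1}$ for $j\in A^+$ proves (i).

For (ii), apply it to $\sigma_j^0G_{\iota(j)-1}^{-1}G_{j-1}(\sigma_j^0)^{-1}$ for
$j\in A$. This map moves points by at most $2/q_{\min(j,\iota(j))}+|I_j|$, so we
get a homeomorphism $h$. The gaps of the Cantor set are dense in its convex hull.
Thus there is an increasing homeomorphism $u$ of $[0,1]$, supported in that hull,
which maps $I_j$ affinely onto $I_{\iota(j)}$ for all $j\in Q$. By
\eqref{eq:model}, $(\id\times u)\circ h$ is the required conjugacy.
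\end{proof}

We name the properties of the family $(f_\omega)$ which we want to reproduce on
other manifolds.

\begin{definition}\label{def:faithful}
Let $M$ be a closed manifold. A Borel family $(P_\omega)_{\omega\in\Omega}$ in
$\Homeo(M)$ is \emph{faithful} if the following hold for all
$\omega=(A,\theta)$ and $\omega'=(A',\theta')$.
\begin{enumerate}[(i)]
\item If $f_\omega$ and $f_{\omega'}$ are conjugate by a homeomorphism supported
in $K_0$, then $P_\omega\sim P_{\omega'}$.
\item If $P_\omega\sim P_{\omega'}$ and $A$ is infinite, then there is an order
isomorphism $\iota\colon A\to A'$ such that $\theta_{j_i}\to0$ implies
$\theta'_{\iota(j_i)}\to0$ for every sequence of distinct $j_i\in A$.
\end{enumerate}
\end{definition}

\begin{definition}
Let $\Phi$ be a smooth diffeomorphism of a closed manifold $M$, none of whose
orbit closures is homeomorphic to $Z$. A \emph{wall} for $\Phi$ is an open subset
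of $M$ which is smoothly identified with $\T\times(0,1)\times N$, for a closed
manifold $N$ (possibly a point), and on which $\Phi=R_\alpha\times\id_N$. We write
$\Phi_\omega$ for the homeomorphism which equals $f_\omega\times\id_N$ on the
wall and $\Phi$ elsewhere.
\end{definition}

\begin{example}\label{ex:walls}
In each of the following analytic circle actions, the element $\alpha\in\T$ has
a wall for which the identification is analytic.
\begin{enumerate}[(i)]
\item Translation of the first coordinate of $\T^d$, $d\geq2$, with
$N=\T^{d-2}$.
\item Rotation of the first coordinate of $\mathrm{S}^n\subset\C\times\R^{n-1}$,
$n\geq2$. The wall is given by
$(x,y,p)\mapsto(\cos(\frac{\pi y}2)e^{2\pi ix},\sin(\frac{\pi y}2)p)$, with
$N=\mathrm{S}^{n-2}$ for $n\geq3$ and $N=\{1\}$ for $n=2$.
\item The induced action on the projective plane, into which the wall of
$\mathrm{S}^2$ embeds.
\item The action $(R_t)$ on the Klein bottle, viewed as the quotient of $\T^2$ by
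$(x,y)\mapsto(x+\frac12,-y)$. The wall is $\{0<y<\frac12\}$.
\end{enumerate}
\end{example}

\begin{proposition}\label{prop:wall}
If $\Phi$ has a wall, then $(\Phi_\omega)_{\omega\in\Omega}$ is faithful.
\end{proposition}

\begin{proof}
A conjugacy $h$ supported in $K_0$ gives the conjugacy $h\times\id_N$ on the
wall, which extends by the identity. This is property (i).

For (ii), call an orbit closure of $\Phi_\omega$ a \emph{band} if it is
homeomorphic to $Z$. A band must lie in some $Z_j\times\{p\}$ with $j\in A^+$ and
$p\in N$. By invariance of domain it has interior there. So by
Lemma~\ref{lem:annuli}(i) the bands are exactly the sets $Z_j\times\{p\}$ with
$j\in A^+$. Between any two gaps of the Cantor set there is a point belonging to
no $I_j$. Hence the union of all bands has the connected components
\[
W_-=(Z_1\cup Z_2)\times N,\quad W_+=(Z_3\cup Z_4\cup Z_5)\times N,\quad
W_j=Z_j\times N\ \ (j\in A).
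\]
The largest number of other bands met by a band is one in $W_-$, two in $W_+$,
and zero in each $W_j$.

A conjugacy $h$ from $\Phi_\omega$ to $\Phi_{\omega'}$ maps bands to bands. It
therefore preserves $W_-$ and $W_+$, and $h(W_j)=W_{\iota(j)}$ for a bijection
$\iota\colon A\to A'$. The part $O$ of the wall strictly between $W_-$ and $W_+$
is the component of $M\setminus(W_-\cup W_+)$ which contains the $W_j$. Thus
$h(O)=O$. Exactly one of the two components of $O\setminus W_j$ has a closure
meeting $W_-$, and it contains $W_i$ precisely when $I_i$ lies to the left of
$I_j$. Hence $\iota$ preserves the order.

By the uniqueness in Lemma~\ref{lem:annuli}(ii), $h$ maps the fibers of $\pi_j$
in a band onto the fibers of the corresponding map in the image band. If
$\theta_{j_i}\to0$, the diameters of the former tend to zero. As $h$ is uniformly
continuous, so do those of the latter, and the same lemma gives
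$\theta'_{\iota(j_i)}\to0$.
\end{proof}

\section{Analytic models on closed manifolds}

Our aim in this section is the following.

\begin{theorem}\label{thm:models}
Let $M$ be a closed analytic manifold of dimension $d\geq2$.
\begin{enumerate}[(i)]
\item Unless $M$ is a surface of negative Euler characteristic, it carries a
faithful family all of whose members have analytic models.
\item It carries a faithful family all of whose members are conjugate to smooth
Kupka--Smale diffeomorphisms.
\end{enumerate}
\end{theorem}

For the manifolds of Example~\ref{ex:walls}, part (i) is a consequence of what we
have already proved.

\begin{remark}\label{rem:insert}
Let $\Phi$ have a wall, put $K=K_0\times N$, and let $F_\omega$ be the map given
by Theorem~\ref{thm:tower}(ii) for $f_\omega$. Let $\Phi_\omega^{\mathrm{sm}}$ be
$F_\omega\times\id_N$ on the wall and $\Phi$ elsewhere. This smooth
diffeomorphism is conjugate to $\Phi_\omega$ by a homeomorphism supported in $K$.
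It is joined to $\Phi$ by a smooth path of diffeomorphisms which equal $\Phi$
outside $K$.

Suppose that $\Phi$ and the identification of the wall are analytic. On the wall
take the product of the structure from Theorem~\ref{thm:tower}(ii) with that of
$N$, and on $M\setminus K$ keep the given structure. The two agree on the
overlap. They define an analytic structure $\mathfrak{a}_\omega$ on $M$ which is
compatible with the smooth structure and preserved by
$\Phi_\omega^{\mathrm{sm}}$. So $\Phi_\omega$ has an analytic model.
\end{remark}

A general manifold has no circle action. We get around this by placing the
sphere of Example~\ref{ex:walls}(ii) inside $M$ as an attractor. Let $d\geq3$ and
$S=\mathrm{S}^{d-1}$, and let $K\subset S$ be as in Remark~\ref{rem:insert}. Let
$X$ be $\alpha$ times the generator of the circle action on $S$, and denote its
flow by $(\Phi^t)$, so that $\Phi^1=\Phi$. Note that $X$ is the restriction of a
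skew-symmetric linear vector field, and that $K$ is a proper compact
$X$-invariant subset of $S$. By a \emph{source} we mean a hyperbolic repelling
zero of a vector field, and its \emph{basin} is its unstable manifold.

\begin{lemma}\label{lem:flow}
Every closed analytic manifold $M$ of dimension $d\geq3$ has an analytic vector
field $Y$ and an open subset analytically identified with $S\times\R$ such that
\begin{enumerate}[(i)]
\item $Y=X-s\,\partial_s$ on $S\times\R$,
\item $K\times\{1\}$ and $K\times\{-1\}$ lie in the basins of two distinct
sources $o_+$ and $o_-$, and
\item all recurrent points of the time-one map of $Y$ outside $S\times\R$ are
fixed.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F1), $M$ has an analytic Riemannian metric and an analytic Morse function.
Let $(\Psi_0^t)$ be the negative gradient flow and $m$ a minimum. Take an analytic
chart about $m$ which is orthonormal at $m$, and in it a round closed ball $D$
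about $m$ so small that it is attracted to $m$ and the flow enters it
transversally. The unstable manifolds of the critical points other than local
maxima are invariant null sets. Hence a non-empty open subset of $\partial D$
lies in the basin of a source $o_+$. As $K\neq S$, some M\"obius transformation
$\beta$ from the closed unit ball onto $D$ maps $K$ into this open set.

The map $(\Phi^tp,e^{-t})\mapsto\Psi_0^t(\beta(p))$ is an analytic diffeomorphism
from $S\times(0,\infty)$ onto the stable manifold of $m$ with $m$ removed. It
takes $X-s\,\partial_s$ to the negative gradient field. Remove $m$ from $M$ and
glue in $S\times\R$ along this map. Then glue in $\R^d$ along the map
$S\times(-\infty,0)\to\R^d\setminus\{0\}$, $(p,s)\mapsto p/|s|$. On $\R^d$ the
vector field becomes $v\mapsto Xv+v$, so the origin is a source $o_-$.

We obtain a closed analytic manifold with an analytic vector field satisfying (i)
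and (ii). Property (iii) holds because every orbit outside
$(S\times\R)\cup\{o_-\}$ is an orbit of the gradient flow. As a smooth manifold,
it arises from $M\setminus\operatorname{int}D$ by attaching the ball
$\{o_-\}\cup(S\times(-\infty,1])$ along $\beta|_S$. Since $\beta$ is defined on
the whole ball, the result is diffeomorphic to $M$, and we conclude by (F1).
\end{proof}

Let $\Psi$ be the time-one map of $Y$. By (ii) and the invariance of $K$, the sets
$K\times\{s\}$ converge to $o_\pm$ as $s\to\pm\infty$. So
$\hat K=(K\times\R)\cup\{o_+,o_-\}$ is compact. If $(J_s)_{s\in\R}$ is a
continuous family of homeomorphisms of $S$ supported in $K$, it follows that
\begin{equation}\label{eq:extend}
(p,s)\mapsto(J_sp,s)\text{ extends by the identity to a homeomorphism of }M.
\end{equation}
In particular, each $P\in\Homeo(S)$ which equals $\Phi$ outside $K$ defines
$\hat P\in\Homeo(M)$ by
\[
\hat P(p,s)=(Pp,s/e)\ \text{ on }S\times\R,\qquad \hat P=\Psi\ \text{ elsewhere}.
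\]
Even for smooth $P$, this map need not be differentiable at the two sources. We
repair this by choosing new charts there.

\begin{lemma}\label{lem:sources}
If $P=\Phi_\omega^{\mathrm{sm}}$, then $\hat P$ has an analytic model.
\end{lemma}

\begin{proof}
On $S\times\R$ take the product of $\mathfrak{a}_\omega$ with the standard
structure of $\R$, and on $M\setminus\hat K$ keep the given structure. This
defines a $\hat P$-invariant analytic structure $\mathfrak{b}$ on
$M\setminus\{o_+,o_-\}$ which is compatible with the smooth structure. We extend
it over $o=o_+$. The point $o_-$ is treated in the same way, with $-s$ in place
of $s$.

Let $B$ be the basin of $o$ and $B^*=B\setminus\{o\}$. The set
$K\times(0,\infty)$ is closed in $B^*$, and $\hat P=\Psi$ on the rest of $B$. By
Remark~\ref{rem:insert} there is a smooth path $(J_s)_{1/e\leq s\leq1}$ of
diffeomorphisms of $S$ supported in $K$, with $J_s=\id$ near $1$ and
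$J_s=\Phi P^{-1}$ near $1/e$. The rule
\[
J_{s/e}\,P=\Phi\,J_s
\]
extends it to a smooth path on $(0,\infty)$ which is still supported in $K$ and
is the identity on a neighborhood of $s=1$. Put $J(p,s)=(J_sp,s)$ on
$K\times(0,\infty)$ and $J=\id$ on the rest of $B$. Then $J$ is a homeomorphism
of $B$ and a diffeomorphism of $B^*$, and $J\hat P=\Psi J$ on $B$.

The flow of $Y$ identifies $B^*$ with $\Sigma\times\R$, where $\Sigma$ is a small
transversal sphere about $o$. Thus $B^*/\Psi\cong\Sigma\times\T$ is a closed
smooth manifold. It carries two compatible analytic structures, one induced by
$J_*\mathfrak{b}$ and one by the given structure of $M$. By (F1) there is an
analytic diffeomorphism from the first to the second which is as
$\mathrm{C}^1$-close to the identity as we wish. Let $\psi$ be its lift to
$\Sigma\times\R$ which is uniformly $\mathrm{C}^1$-close to the identity. It
commutes with $\Psi$ and extends to a homeomorphism of $B$ fixing $o$.

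Now $\kappa=\psi J$ is a homeomorphism of $B$ which conjugates $\hat P$ to $\Psi$
and takes $\mathfrak{b}$ to the given structure on $B^*$. Pulling back the given
structure of $B$ under $\kappa$ therefore extends $\mathfrak{b}$ over $o$ in a
$\hat P$-invariant way. Doing this at both sources, we get a $\hat P$-invariant
analytic structure on all of $M$.

It remains to see that the new manifold is diffeomorphic to $M$. Let $J'$ equal
$J$ on $K\times[1,\infty)$ and the identity elsewhere. Write
$\psi(z)=\exp_zv(z)$ for a product metric on $\Sigma\times\R$, and set
$\psi'(z)=\exp_z(\chi(z)v(z))$. Here $\chi$ is a fixed smooth function with
compact support in $B$ which equals $1$ near $o$. If $\psi$ is close enough to
the identity, then $\psi'$ is a diffeomorphism of $B^*$. So $\psi'J'$ is a
diffeomorphism of $B^*$ which equals $\kappa$ near $o$ and is the identity
outside a compact subset of $B$. The two basins are disjoint, and the two maps
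obtained in this way combine to a diffeomorphism from the new manifold onto $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
(i) If $d=2$, then by (F1) we may assume that $M$ is one of the four surfaces in
Example~\ref{ex:walls}. Proposition~\ref{prop:wall} and Remark~\ref{rem:insert}
then apply.

If $d\geq3$, put $P_\omega=\widehat{\Phi_\omega}$. By \eqref{eq:extend}, a
conjugacy on $S$ supported in $K$ extends to a conjugacy on $M$. This gives
property (i) of Definition~\ref{def:faithful}. Together with
Remark~\ref{rem:insert} and Lemma~\ref{lem:sources}, it also shows that
$P_\omega$ has an analytic model.

The recurrent points of $\Phi_\omega$ which are not fixed are dense in $S$ by
Lemma~\ref{lem:annuli}(i) and \eqref{eq:model}. The map $P_\omega$ has no such
points in $S\times(\R\setminus\{0\})$, and none outside $S\times\R$ by
Lemma~\ref{lem:flow}(iii). So their closure is $S\times\{0\}$. A conjugacy from
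$P_\omega$ to $P_{\omega'}$ thus restricts to one from $\Phi_\omega$ to
$\Phi_{\omega'}$, and property (ii) follows from Proposition~\ref{prop:wall}.

(ii) Let $N$ be a point if $d=2$, and $N=\mathrm{S}^{d-2}$ otherwise. Embed
$\T\times\R\times N$ as an open subset of a chart of $M$, and put
$W=\T\times[0,1]\times N$. Choose a smooth function $u\geq0$ on $M$ with zero set
$W$ which is a Morse function on $M\setminus W$. We can arrange that, for some
$c>0$, the set $\{u\leq c\}$ is a neighborhood of $W$ of the form
$\T\times I\times N$, on which $u$ depends only on $y\in I$ and has no critical
points outside $W$.

By \cite{Sma61} there is a descending gradient-like vector field for $u$ which
equals $-u'(y)\partial_y$ on $\{u\leq c\}$ and whose zeros in $\{u>c\}$ are
hyperbolic with transversal stable and unstable manifolds. Add
$\alpha\chi(y)\partial_x$ to it, where $\chi=1$ on $W$ and $\chi$ has support in
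$\{u<c\}$. Let $\Phi$ now denote the time-one map of the sum. On $W$ it is
$R_\alpha\times\id_N$, and $u$ decreases strictly along all other non-constant
orbits. So the interior of $W$ is a wall, and $(\Phi_\omega)$ is faithful by
Proposition~\ref{prop:wall}.

By Lemma~\ref{lem:annuli}, the periodic points of $\Phi_\omega^{\mathrm{sm}}$ are
the zeros in $\{u>c\}$. Orbits connecting them stay in $\{u>c\}$, where nothing
has been changed. Hence $\Phi_\omega^{\mathrm{sm}}$ is Kupka--Smale.
\end{proof}

\section{The conjugacy problem}

We can now prove the theorem stated in the introduction. On tori we obtain a
little more.

\begin{theorem}\label{thm:main}
Let $M$ be a closed analytic manifold of dimension $d\geq2$. Conjugacy is
neither Borel nor classifiable by countable structures on $\KS(M)$. The same is
true on $\Diff^{\mathrm{an}}(M)$ unless $M$ is a surface of negative Euler
characteristic.

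For $M=\T^d$, isomorphism of linear orders is Borel reducible to conjugacy of
volume-preserving analytic diffeomorphisms without periodic points. In
particular, conjugacy on $\Diff^{\mathrm{an}}(\T^d)\cap\KS(\T^d)$ is a complete
$\Sigma^1_1$ set.
\end{theorem}

We first translate linear orders into parameters.

\begin{lemma}\label{lem:orders}
There is a Borel map $L\mapsto\omega_L$ from linear orders on $\N$ to $\Omega$
such that, for every faithful family, $L\cong L'$ if and only if
$P_{\omega_L}\sim P_{\omega_{L'}}$.
\end{lemma}

\begin{proof}
The lexicographic product $L\times\mathbb{Q}$ is a countable dense order without
endpoints. The back-and-forth construction, always using the least available
index, gives an isomorphism $L\times\mathbb{Q}\to Q$ which is a Borel function of
$L$. Let $A_L$ be the image of $L\times\{0\}$, and put $\omega_L=(A_L,0)$.

If $L\cong L'$, then an order automorphism of $Q$ maps $A_L$ onto $A_{L'}$. So
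$P_{\omega_L}\sim P_{\omega_{L'}}$ by Lemma~\ref{lem:conj}(ii). Conversely, a
conjugacy yields $L\cong A_L\cong A_{L'}\cong L'$ by
Definition~\ref{def:faithful}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal{D}$ be one of the two classes in the first paragraph of the
theorem, and let $(P_\omega)$ be the corresponding family from
Theorem~\ref{thm:models}. The set
\[
\mathcal{R}=\{(\omega,F)\in\Omega\times\mathcal{D}\mid
hP_\omega=Fh\text{ for some }h\in\Homeo(M)\}
\]
is $\Sigma^1_1$ and projects onto $\Omega$.

By Lemma~\ref{lem:orders}, two linear orders $L$ and $L'$ are non-isomorphic
exactly when there are $F,F'\in\mathcal{D}$ with
$(\omega_L,F),(\omega_{L'},F')\in\mathcal{R}$ and $F\not\sim F'$. If conjugacy on
$\mathcal{D}$ were Borel, this condition would be $\Sigma^1_1$. Suslin's theorem
would then make isomorphism of linear orders Borel, contradicting (F2).

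Next suppose that conjugacy on $\mathcal{D}$ is classifiable by countable
structures. Fix a sequence $(j_i)$ which is strictly increasing in the order of
$Q$, and let $A=\{j_i\mid i\in\N\}$. For $t\in\R^\N$ define
$\omega(t)=(A,\theta)$ by $\theta_{j_i}=\min(|t_i|,\frac14)$ and $\theta_j=0$ for
$j\notin A$. By the Jankov--von Neumann theorem there is a Baire measurable map
$t\mapsto F_t$ with $(\omega(t),F_t)\in\mathcal{R}$. If $t_i-t_i'\to0$, then
$F_t\sim F_{t'}$ by Lemma~\ref{lem:conj}(i). So (F3) gives a comeager set
$E\subset\R^\N$ such that all $P_{\omega(t)}$ with $t\in E$ are conjugate.

For each $n$, the pairs $(t,t')$ with $|t_i|<1/n$ and $|t_i'|>1$ for some $i>n$
form a dense open set. Pick $(t,t')\in E\times E$ lying in all of these sets, and
write $\omega(t)=(A,\theta)$ and $\omega(t')=(A,\theta')$. Along a subsequence we
have $\theta_{j_i}\to0$ and $\theta'_{j_i}=\frac14$. The only order automorphism
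of $A$ is the identity, so this contradicts Definition~\ref{def:faithful}(ii).

Finally, let $M=\T^d$. The family $(f_\omega\times\id_{\T^{d-2}})$ is faithful by
Example~\ref{ex:walls}(i) and Proposition~\ref{prop:wall}. With $\tilde f_\omega$
as in Theorem~\ref{thm:tower}(i), the map
$L\mapsto\tilde f_{\omega_L}\times\id_{\T^{d-2}}$ is Borel, and it is a reduction
by Lemma~\ref{lem:orders}. Its values are analytic and volume-preserving. By
Lemma~\ref{lem:annuli} they have no periodic points, so they are Kupka--Smale.
Conjugacy is $\Sigma^1_1$, and its completeness follows from (F2).
\end{proof}

\begin{remark}
Unlike the models of \cite{EK23}, ours are not canonical. On a general manifold
they depend on applications of (F1), which we have not made in a Borel way. This
is why Theorem~\ref{thm:main} asserts completeness only for tori.
\end{remark}

\begin{remark}\label{rem:open}
We do not know whether conjugacy of analytic diffeomorphisms is Borel on a
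surface of negative Euler characteristic. Such a surface has no non-trivial
circle action, and Lemma~\ref{lem:flow} needs a third dimension. By
Proposition~\ref{prop:wall} and Remark~\ref{rem:insert}, it would be enough to
find one analytic diffeomorphism of the surface with an analytic wall for the
number $\alpha$ of Section~2.
\end{remark}

\end{document}
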